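\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Number of Stable Matchings]{Gaussian Approximation for the Number of Stable Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the number $S_n$ of stable matchings of $n$ men and $n$ women with independent uniform preferences. Lennon and Pittel (2009) showed that $S_n$ is of order $n\log n$ with asymptotic probability at least $0.84$, and asked whether this probability is one. We answer their question and find the limit law: $(S_n-e^{-1}n\log n)/(n\sqrt{\log n\log\log n})$ converges in distribution to a centered Gaussian variable with variance $e^{-3}/(8\log2-4)$. The proof describes stable matchings and their rotations by empty regions.
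\end{abstract}

\maketitle

\section{Introduction}

Let $(X_{ij},Y_{ij})$, $1\le i,j\le n$, be independent uniform points in $[0,1]^2$. Man $i$ ranks the women by increasing $X_{ij}$, and woman $j$ ranks the men by increasing $Y_{ij}$. If $(i,j)$ is a couple in a perfect matching $M$, put $x_i(M):=X_{ij}$ and $y_j(M):=Y_{ij}$. The matching is \emph{stable} if no point $(X_{ij},Y_{ij})$ falls in its box
\[
R_{ij}(M):=[0,x_i(M))\times[0,y_j(M)).
\]
We study the sum of scores
\[
S_n:=\sum_M\one\{M\text{ is stable}\}.
\]

Gale and Shapley \cite{GS} proved that $S_n\ge1$. Knuth \cite{Kn} expressed $\E S_n$ as an integral and asked for its growth. Pittel showed that $\E S_n\sim e^{-1}n\log n$ \cite{P89}, and that $S_n\ge n^{1/2-o(1)}$ with high probability \cite{P92}. The strongest earlier result known to us is due to Lennon and Pittel \cite{LP}, who proved
\begin{equation}\label{eq:LP}
\E S_n^2\sim\big(e^{-2}+\tfrac12e^{-3}\big)n^2\log^2n.
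\end{equation}
They deduced that at least a fraction $0.84$ of all instances have of order $n\log n$ stable matchings, and left open whether this fraction tends to one. By \eqref{eq:LP}, the standard deviation is comparable to the mean, so two moments cannot decide the question.

The aim of this paper is to determine the limit law of $S_n$. Our setting resembles that of Bhattacharjee and Molchanov \cite{BM}. They localize a score by a random region of arbitrary shape instead of a ball, and measure dependence by the content of such regions. Their main example is a minimal point $x$ of a Poisson process, whose region is the long and thin empty box $[0,x]$. A stable matching is minimal in the same sense, with one box for every pair $(i,j)$. Its region involves the whole input, and the Gaussian bound of \cite{BM} does not apply. However, the content of the joint region of a chain of matchings has a simple form. This gives an exact intensity formula for chains. A short cyclic exchange of partners adds only thin strips to the region, and their content determines how long the exchange remains possible. In this way $S_n$ is reduced to a Poisson functional whose stabilization regions are quadrants.

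Several ideas are borrowed. The intensity formula extends the integrals for one and two matchings in \cite{Kn,P89,LP}. Explaining an excess variance by short cycles goes back to Robinson and Wormald \cite{RW}. The limiting functional is a Poisson cascade of the kind introduced in \cite{BaM}, and we truncate it by a barrier, as is customary for multiplicative chaos \cite{Be}.

\section{Notation and main results}

Put
\[
L:=\log n,\qquad \ell:=\lfloor e^{\sqrt L}\rfloor,\qquad \ell_1:=\ell^{300},\qquad H_k:=\sum_{j=2}^k\frac1j.
\]
Throughout, $n$ is large. A quantity is \emph{negligible} if it is $O(L^{-A})$ for every $A$. Positive constants $C,c$ may depend on the fixed integer $r$ below.

We use the following classical facts, see \cite{IL} and \cite[Chapters~1 and~2]{GI}. For stable matchings, write $M\le M'$ if $x_i(M)\le x_i(M')$ for all $i$. Then $y_j(M)\ge y_j(M')$ for all $j$. This order is a lattice, in which the meet (join) gives each man the better (worse) of his two wives. A \emph{rotation} of length $k\ge2$ \emph{exposed} at $M$ is a cycle of $k$ couples of $M$ in which each man moves to the wife of the next, she being the first woman on his list who prefers him to her husband. The rotations carry a partial order such that stable matchings correspond, as a lattice, to down-sets of rotations. We identify $M$ with its down-set. Rotations sharing a man are comparable. The rotations exposed at $M$ are the minimal elements outside $M$. The maximal elements of $M$ are those whose reversal is exposed at $M$ when the sexes are interchanged.

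A rotation is \emph{free} at $M$ if it is minimal outside $M$ or maximal in $M$. Let $A_k^+(M)$ and $A_k^-(M)$ count the rotations of these two kinds with length at most $k$. Let $d(M,M')$ be the number of men with different wives in $M$ and $M'$. The \emph{time} of $M$ is
\[
\tau(M):=\log\sum_ix_i(M).
\]

A \emph{chain} is a sequence $M_1<\dots<M_r$ of stable matchings. Consider a rotation of length $k\le\ell_1$ that is free at some $M_h$. Let $J$ be the set of all such $h$, and let $b$ be the number of members of the chain that do not contain the rotation. Then $J$ is an interval and $\min J-1\le b\le\max J$. We call $(k,J,b)$ the \emph{type} of the rotation, and let $Z$ be the vector counting the rotations of each type.

The limiting object is a Poisson process of \emph{particles} $(k,u,v)$, with length $k\in\{2,3,\dots\}$ and real $u<v$, of intensity $4ke^{-2k(v-u)}\diff u\diff v$. A particle is \emph{alive} at $\tau$ if it lies in the quadrant $u<\tau<v$. The mean number of particles of length $k$ alive at both $\tau$ and $\tau'$ is
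\begin{equation}\label{eq:overlap}
k^{-1}e^{-2k|\tau-\tau'|}.
\end{equation}
Given $\tau=(\tau_1<\dots<\tau_r)$, let $\lambda_k(J)$ be the mean number of particles of length $k$ that are alive at $\tau_h$ exactly for $h\in J$. Let $Z^*_\tau$ have independent Poisson entries, the entry $(k,J,b)$ having mean $\lambda_k(J)$.

\begin{theorem}\label{thm:chain}
Fix $r\ge1$. Let $G$ be measurable, with $|G|\le1$, and vanishing unless all its time arguments lie in $[3\log L,L-3\log L]$. Then, uniformly in $G$,
\[
\E\sum_{M_1<\dots<M_r}G\big((\tau(M_h))_{h\le r},Z\big)
=\Big(\frac ne\Big)^r\int_{\tau_1<\dots<\tau_r}\E\, G(\tau,Z^*_\tau)\diff\tau+O(n^{r-c}).
\]
\end{theorem}

Our main result is the following application.

\begin{theorem}\label{thm:CLT}
As $n\to\infty$,
\[
\frac{S_n-e^{-1}n\log n}{n\sqrt{\log n\,\log\log n}}
\]
converges in distribution to a centered Gaussian random variable with variance $e^{-3}/(8\log2-4)$. In particular, $S_n/(n\log n)\to e^{-1}$ in probability.
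\end{theorem}

The last statement answers the question of \cite{LP}. The normalization is of smaller order than the standard deviation, so the term $\frac12e^{-3}$ in \eqref{eq:LP} comes from rare instances. We do not use \eqref{eq:LP}, and we do not obtain a rate of convergence in Theorem~\ref{thm:CLT}.

Section~\ref{sec:regions} contains the intensity formula and its first consequences. In Section~\ref{sec:number} we deduce Theorem~\ref{thm:CLT} from Theorem~\ref{thm:chain}. The latter is proved in Section~\ref{sec:proof}, with one concentration estimate deferred to the Appendix.

\section{Stabilization regions of chains}\label{sec:regions}

For a chain, write $x_i^h:=x_i(M_h)$, $y_j^h:=y_j(M_h)$ and $s_h:=e^{\tau(M_h)}$, with $x_i^0=s_0=y_j^{r+1}=0$ and $y_j^0=\infty$. Put
\[
u_i^h:=x_i^h-x_i^{h-1},\qquad U_h:=s_h-s_{h-1},\qquad \alpha_h:=U_h/s_h.
\]
Step $h$ leads from $M_{h-1}$ to $M_h$, and $B_h$ is the set of women who get a new husband in it. Both $B_1$ and $B_{r+1}$ consist of all women. An \emph{edge} is a couple in some $M_h$. The region $\bigcup_hR_{ij}(M_h)$ is a staircase of area
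\begin{equation}\label{eq:p}
p_{ij}=\sum_hu_i^hy_j^h=\sum_hx_i^h(y_j^h-y_j^{h+1}).
\end{equation}

Given the times, we define a reference law $\Q_\tau$ for these data; the same symbol denotes expectation. Let $\xi_j^h,\zeta_j^h$ be independent standard exponential variables. Set
\[
y_j^h:=\min\{y_j^{h-1},\xi_j^h/U_h\},\qquad B_h:=\{j:y_j^h<y_j^{h-1}\}.
\]
Starting from a fixed matching, at step $h$ give the husband of $j\in B_h$ the increment $U_h\zeta_j^h/\sum_{j'\in B_h}\zeta_{j'}^h$, and then permute the husbands of $B_h$ uniformly. Thus each woman follows the minimal points of her own planar Poisson process. By lack of memory, the events $\{j\in B_h\}$ are independent with probabilities $\alpha_h$. Given these events, the variables
\begin{equation}\label{eq:dec}
s_h(y_j^h-y_j^{h+1}),\qquad j\in B_{h+1},\ 1\le h\le r,
\end{equation}
are independent standard exponentials.

The data are \emph{admissible} if all $B_h$ are nonempty, all $x_i^h,y_j^h$ with $h\ge1$ are at most one, and no couple is formed twice. In particular, no woman in $B_h$, $h\ge2$, may keep her husband. Define
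\[
w:=\prod_{h=1}^r\frac{|B_h|}{n\alpha_h},\qquad
\Psi:=\one\{\text{admissible}\}\,e^{\sum_{i,j}p_{ij}}\prod_{\text{non-edges}}(1-p_{ij}).
\]
Note that $\Psi\le\bar\Psi:=\one\{\text{admissible}\}\exp(\sum_{\text{edges}}p_{ij})$.

\begin{lemma}\label{lem:formula}
For a nonnegative function $F$ of the chain and the input,
\[
\E\sum_{M_1<\dots<M_r}F=n^r\int_{\tau_1<\dots<\tau_r}\Q_\tau[w\Psi\bar F]\diff\tau,
\]
where $\bar F$ is the mean of $F$ when the points of the non-edges are independent and uniform outside their staircases. Moreover,
\begin{equation}\label{eq:Psi}
\Q_\tau\big[\bar\Psi^2\,\big|\,(M_h),(B_h),(x_i^h)\big]\le C.
\end{equation}
\end{lemma}

\begin{proof}
Since $x^h$ increases and $y^h$ decreases in $h$, the point of an edge never lies in its staircase. So we sum over the matchings and integrate $\bar F\prod_{\text{non-edges}}(1-p_{ij})$ over the points of the edges. By \eqref{eq:p}, the integrand equals $\Psi\bar F\prod_h\exp(-U_h\sum_jy_j^h)$. If $|B_h|=k$, there are $k!$ permutations, and the increments with total in $\diff U_h$ have volume $U_h^{k-1}\diff U_h/(k-1)!$. Step $h$ therefore carries the measure
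\[
\frac k{U_h}\diff U_h\prod_{j\in B_h}\one\{y_j^h<y_j^{h-1}\}U_he^{-U_hy_j^h}\diff y_j^h\prod_{j\notin B_h}e^{-U_hy_j^{h-1}}.
\]
The two products form the transition law under $\Q_\tau$, and $\prod_h\diff U_h=\prod_hs_h\diff\tau_h$. This proves the formula.

For \eqref{eq:Psi}, use the second sum in \eqref{eq:p} and the fact that everyone belongs to at most $r$ edges. For admissible data, an index $h$ with $s_h<4r$ contributes at most $4r^2$ to $\log\bar\Psi$. Any other $h$ contributes a combination of the variables \eqref{eq:dec} with coefficients at most $1/4$ that sum to at most $r$. It remains to note that $(1-2t)^{-1}\le e^{4t}$ for $0\le t\le1/4$.
\end{proof}

The probability law $w\Q_\tau$ is obtained by forcing one uniformly chosen woman into each $B_h$. Under it, $\max_jy_j^1\le1$ has probability at most $s_1^{n-r}$. By \eqref{eq:Psi} and the Cauchy--Schwarz inequality, the expected number of chains with $\tau_1<-1$ is at most $e^{-cn}$. We always count chains with weights $e^{o(n)}$, so we may and do restrict all times to $[-1,L]$. If $F$ depends only on the times and the matchings, then
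\begin{equation}\label{eq:crude}
\E\sum_{M_1<\dots<M_r}F\le Cn^r\int\Q_\tau[wF]\diff\tau.
\end{equation}
With Chernoff's bound, this gives, for $n^{-1/2}\le\delta\le1$ and $h\ge2$,
\begin{equation}\label{eq:gap}
\E\#\{\text{chains with }\tau_h-\tau_{h-1}\ge\delta,\ |B_h|\le n\delta/4\}\le e^{-c\sqrt n}.
\end{equation}
For a step with time gap $t$ we have $\alpha=1-e^{-t}$. Hence, for $1\le k<n$,
\begin{equation}\label{eq:beta}
n\,\Q_\tau\Big[\frac{|B|}{n\alpha};|B|=k\Big]\diff t
=k\binom nk\alpha^{k-1}(1-\alpha)^{n-k-1}\diff\alpha.
\end{equation}
This is $n/(n-k)$ times the $\mathrm{Beta}(k,n-k)$ distribution.

The husbands in $M_1<M_2$ differ by a permutation of $B_2$, whose cycles we call the cycles of the pair. A \emph{link} is a pair $(i,j)$ with $x_i^1<X_{ij}<x_i^2$ and $y_j^2<Y_{ij}<y_j^1$. By stability, every $(i,j)$ with $X_{ij}<x_i^2$ and $Y_{ij}<y_j^1$ is a link. So a cycle that meets no link is a rotation, minimal outside $M_1$ and maximal in $M_2$.

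\begin{lemma}\label{lem:pairs}
Let $1\le k\le n/2$, let $\pi_k$ be a uniform permutation of $k$ elements, and consider pairs $M_1<M_2$ with $d(M_1,M_2)=k$.
\begin{enumerate}
\item[(a)] If $F\in[0,1]$ depends only on the cycle lengths, then $\E\sum F\le CnL\,\E F(\pi_k)$.
\item[(b)] The expected number of pairs in which a link meets a cycle of length at most $m$ is at most $CLmk$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:crude} and \eqref{eq:beta}. For (b), requiring a given non-edge $(i,j)$ to be a link replaces $1-p_{ij}$ by $v:=u_i^2(y_j^1-y_j^2)$. This replaces $\Psi$ by at most $e\bar\Psi v$. Given the matchings, the $L^2$-norm of $v$ is at most $2U_2/(ks_1)=2\alpha_2/(k(1-\alpha_2))$. Its mean under the Beta law is $O(1/n)$. Finally, $\pi_k$ has on average at most $m$ elements in cycles of length at most $m$, so there are on average at most $2mk$ choices of $(i,j)$.
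\end{proof}

Let $D_k(M)$ be the number of stable $M'\le M$ with $d(M',M)\le k$. Lemma~\ref{lem:pairs} bounds its average by $Ck$. Its typical value is smaller.

\begin{lemma}\label{lem:few}
For $k\le n^{0.6}$, the expected number of stable $M$ with $D_k(M)>k^{0.99}$ is at most $CnLk^{-0.01}$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Put $m:=\lceil k^{1/3}\rceil$. Among the $M'<M$ counted by $D_k(M)$, let $D'$ count those with no cycle of length at most $m$. Let $D''$ count those in which a link meets such a cycle. If no link meets these cycles, they are maximal in $M$ and can be added to $M'$. Therefore
\[
D_k\le2^{A_m^-}(1+D')+D''.
\]
The probability $q_j$ that $\pi_j$ has no cycle of length at most $m$ satisfies $q_0=1$ and $jq_j=\sum_{0\le i<j-m}q_i$. By induction, $q_j\le1/m$ for $j\ge1$. Lemma~\ref{lem:pairs} now gives
\[
\E\sum_M(1+D')\le CnLk/m,\qquad \E\sum_MD''\le CLmk^2\le CnLk^{2/3}.
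\]

With $z:=\sqrt2-1$, expand $2^{A_m^-/2}=(1+z)^{A_m^-}$ over sets of maximal rotations. Removing a nonempty set gives a pair all of whose cycles have length at most $m$, with a factor $z$ for each cycle. Pairs at distance above $n/2$ contribute at most $C(nL)^2z^{n/(2m)}=o(1)$. By Lemma~\ref{lem:pairs}(a) and the exponential formula for permutations,
\[
\E\sum_M2^{A_m^-/2}\le CnL\exp\Big(z\sum_{j\le m}\frac1j\Big)\le CnLm^{0.415}.
\]
By Markov's inequality, the bounds $2^{A_m^-}\le m^{0.9}$, $1+D'\le km^{-0.95}$ and $D''\le k^{0.9}$ hold for all but an expected $CnLm^{-0.035}$ matchings. Together they give $D_k\le k^{0.99}$.
\end{proof}

\section{Number of stable matchings}\label{sec:number}

In this section we prove Theorem~\ref{thm:CLT}. We first treat the particle process and then transfer the result to matchings.

Let $N_k(\tau)$ count the particles of length at most $k$ alive at $\tau$, and put $W_k(\tau):=2^{N_k(\tau)}e^{-H_k}$. A $j$-element set has $2^j-1-j$ subsets with at least two elements. So \eqref{eq:overlap} and the Poisson generating functional give, for $\tau_1<\dots<\tau_r$ and $k_h\le k_h'$,
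\begin{equation}\label{eq:prod}
\E\prod_{h=1}^r\frac{W_{k'_h}(\tau_h)}{W_{k_h}(\tau_h)}
=\exp\Big(\sum_{k\ge2}\frac1k\sum_Je^{-2k(\tau_{\max J}-\tau_{\min J})}\Big),
\end{equation}
where $J$ runs over the subsets of $\{h:k_h<k\le k_h'\}$ with $|J|\ge2$.

Set $\gamma:=4\log2-2$, $\ell_0:=\lfloor L^{1/(2\gamma)}\rfloor$ and $\theta:=\sqrt L/\log^7L$. Define two truncated scores
\begin{align*}
f&:=W_{\ell_0}\one\{W_k\le\theta k\text{ for all }k\le\ell_0\},\\
g&:=W_\ell\one\{W_k\le\sqrt L\,k\text{ for all }k\le\ell,\ W_\ell\le\ell^{0.4}\}.
\end{align*}
Then $f\le L^2$ and $g\le\ell^{0.4}$. For a score $\varphi$, put
\[
T(\varphi):=\int_I\varphi(\tau)\diff\tau,\qquad I:=[4\log L,L-4\log L].
\]

\begin{lemma}\label{lem:cov}
We have $\E T(g)=L+O(\sqrt L)$. For $\varphi,\psi\in\{f,g\}$,
\[
\Cov(T(\varphi),T(\psi))\sim\sigma_n^2:=\frac{L\log L}{2e\gamma}.
\]
\end{lemma}

\begin{proof}
Under the law tilted by $W_\ell(0)$, the increments of $N_k(0)$, $k\le\ell$, are independent Poisson with means $2/k$. So $W_ke^{-H_k}$ is a martingale with mean one. Since $e^{H_k}\le k$, the barrier $\sqrt L\,k$ is crossed with probability at most $L^{-1/2}$. Since $2\log2-1<0.4$, the event $W_\ell>\ell^{0.4}$ has probability at most $\ell^{-c}$. This proves the first claim.

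Let $t\ge1$. Given the particles alive at both $0$ and $t$, the scores $\varphi(0)$ and $\psi(t)$ are independent. The number $j$ of these particles is Poisson with mean $O(e^{-4t})$. The conditional means of the scores lie in $[0,2^j]$ and are constant on $\{j=0\}$. Hence $|\Cov(\varphi(0),\psi(t))|\le Ce^{-4t}$. It remains to show that
\begin{equation}\label{eq:near}
\int_0^1\E[\varphi(0)\psi(t)]\diff t\sim\frac{\log\ell_0}{2e}.
\end{equation}

Let $m,m'\in\{\ell_0,\ell\}$ be the cutoffs of $\varphi,\psi$. By \eqref{eq:prod},
\[
\Gamma(t):=\E[W_m(0)W_{m'}(t)]=\exp\sum_{k=2}^{m\wedge m'}\frac{e^{-2kt}}k\le C\min\{m,m',1/t\},
\]
and $\Gamma(t)\sim1/(2et)$ when $t\to0$ and $\ell_0t\to\infty$. The integrand in \eqref{eq:near} is $\Gamma(t)$ times the probability that both truncations are respected, under the law tilted by $W_m(0)W_{m'}(t)$. Under this law, the increments of $N_k(0)$ are independent Poisson. Their means are $2(1+e^{-2kt})/k$ for $k\le m\wedge m'$, and $2/k$ for $m'<k\le m$. Fix $\eps>0$ and put $k_0:=\min\{\lfloor1/t\rfloor,\ell\}$.

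Suppose $t\ge\ell_0^{\eps-1}$. For $k\le k_0$, the variable $\log(W_k(0)/k)$ has mean $\gamma\log k+O(1)$ and variance $O(\log L)$. For $k_0<k\le m$, the mean of $W_k(0)/W_{k_0}(0)$ is at most $Ck/k_0$. Kolmogorov's inequality in the first range and Doob's inequality in the second give, uniformly in $t$,
\[
\max_{k\le m}\log\frac{W_k(0)}k\le\frac{1-\eps}2\log L+O_{\mathbf P}(\sqrt{\log L}).
\]
If $m=\ell$, then also $N_\ell(0)=(2+o_{\mathbf P}(1))\log\ell$. The same holds at time $t$, so both truncations are respected with probability tending to one. This range contributes $(1-\eps+o(1))\log\ell_0/(2e)$.

The range $\ell_0^{-1-\eps}\le t\le\ell_0^{\eps-1}$ contributes at most $C\eps\log\ell_0$.

Finally, let $t<\ell_0^{-1-\eps}$. If one of the scores is $f$, then $\Gamma\le C\ell_0$ and the contribution is $O(1)$. If both are $g$, then $\sqrt L\le Ck_0^{\gamma/(1+\eps)}$. By Chernoff's bound, the tilted probability of $W_{k_0}(0)\le\sqrt L\,k_0$ is $O(k_0^{-c(\eps)})$ with $c(\eps)>0$. The contribution is again bounded. Letting $\eps\to0$ proves \eqref{eq:near}.
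\end{proof}

\begin{lemma}\label{lem:mom}
All moments of $(T(f)-\E T(f))/\sigma_n$ converge to those of the standard Gaussian law.
\end{lemma}

\begin{proof}
Let $r\ge3$, $0\le\tau_1<\dots<\tau_r\le1$ and $t_h:=\tau_h-\tau_{h-1}$. Put $k_1=k_2=1$ and $k_h:=\min\{\ell_0,\lceil1/t_h\rceil\}$ for $h\ge3$. We use $f\le W_{\ell_0}$ at $\tau_1,\tau_2$, and $f\le\theta k_hW_{\ell_0}/W_{k_h}$ at the other times. In \eqref{eq:prod}, a set $J$ with $\max J=h\ge3$ adds at most $\sum_{k_h<k\le\ell_0}e^{-2kt_h}/k\le C$ to the exponent. The only other set is $\{1,2\}$. Hence
\[
\E\prod_hf(\tau_h)\le C\theta^{r-2}\prod_{h=2}^r\min\{\ell_0,1/t_h\},
\qquad
\E\Big(\int_0^1f\Big)^r\le C\theta^{r-2}\log^{r-1}L.
\]

Split $I$ into at most $L$ intervals, all but one of unit length. The probability that a particle with lifetime above $\log^2L$ is alive somewhere in $I$ is negligible. Without such particles, intervals at distance above $\log^2L$ depend on disjoint sets of particles. Since $f\le L^2$, a joint cumulant of $r$ of the integrals is negligible unless the intervals lie within distance $C\log^2L$ of each other. By H\"older's inequality, the $r$-th cumulant of $T(f)$ is
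\[
O\big(L\theta^{r-2}\log^{3(r-1)}L\big)=o(\sigma_n^r).
\]
The second cumulant is given by Lemma~\ref{lem:cov}.
\end{proof}

We return to matchings. Call a stable $M$ \emph{reduced} if $A_\ell^-(M)=0$. For a score $\varphi$, define $\varphi(M)$ by substituting $A_k^+(M)$ for $N_k(\tau)$. Put
\[
\varkappa:=ne^{-1-H_\ell},
\]
which is of order $n/\ell$.

All members of a chain are reduced exactly when no type with $k\le\ell$ and $b<\max J$ occurs. For $Z^*_\tau$ this has probability
\[
\exp\Big(-\sum_{k\le\ell}\sum_J|J|\lambda_k(J)\Big)=e^{-rH_\ell}.
\]
The entries with $b=\max J$ are independent of this event and are distributed as the particle counts. So, for $|G|\le\ell^r$ with times restricted as in Theorem~\ref{thm:chain},
\begin{equation}\label{eq:reduced}
\begin{split}
&\varkappa^{-r}\E\sum_{\substack{M_1<\dots<M_r\\ \text{reduced}}}G\big((\tau(M_h),(A_k^+(M_h))_{k\le\ell})_h\big)\\
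&\qquad=\int_{\tau_1<\dots<\tau_r}\E\, G\big((\tau_h,(N_k(\tau_h))_{k\le\ell})_h\big)\diff\tau+O(n^{-c}).
\end{split}
\end{equation}

Call $M$ \emph{good} if it is reduced, $\tau(M)\in I$, and $D_k(M)\le d_k$ for all powers of two $k\in[\ell,n^{0.6}]$. Here $d_k:=k\ell^{-0.95}$ for $k\le\ell_1$, and $d_k:=k^{0.99}$ otherwise. Define
\[
V(\varphi):=\varkappa^{-1}\sum_{M\text{ good}}\varphi(M).
\]
Let $\varkappa^2\Upsilon$ be the number of ordered pairs of good matchings that are equal or incomparable.

\begin{lemma}\label{lem:good}
For $\varphi\in\{1,f,g\}$, the difference $\E V(\varphi)-\E T(\varphi)$ is negligible. Moreover, $\E\Upsilon\le\ell^{-0.9}$.
\end{lemma}

\begin{proof}
By \eqref{eq:reduced}, the first claim holds if the conditions on $D_k$ are dropped. By Lemma~\ref{lem:few}, those with $k>\ell_1$ exclude an expected $O(nL\ell^{-3})$ matchings, each of weight at most $\ell^{0.4}/\varkappa$. For $k\le\ell_1$ we have $D_k\le2^{A_k^-}$, unless $M$ belongs to a pair at distance at most $\ell_1$ that has a link. By Lemma~\ref{lem:pairs}(b), the expected number of such $M$ is $n^{o(1)}$. Now apply Theorem~\ref{thm:chain} with $r=1$. In its Poisson law, $2^{A_k^--A_\ell^-}$ has mean at most $k/\ell$ and is independent of all counts of lengths up to $\ell$. It exceeds $d_k$ with probability at most $\ell^{-0.05}$. Summing over $k$ proves the first claim.

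Equal pairs contribute $O(L/\varkappa)$ to $\E\Upsilon$. For an incomparable pair, consider the chain
\[
M\cap M'<M<M\cup M',
\]
which determines $M'$. Let $k_1,k_2$ be the sizes of its last two steps. They count the men who prefer $M'$ and $M$, respectively, so by symmetry we may take $k_1\le k_2$. Some maximal rotation of $M$ is missing from $M'$, whence $k_1>\ell$. The two steps involve disjoint sets of women. Given their sizes, this has reference probability at most $e^{-k_1k_2/n}$. By \eqref{eq:crude}, the expected number of pairs with $k_1k_2>nL^2$ is $o(1)$.

For the remaining pairs, choose a power of two $k$ with $k/2<k_1\le k$. Then $\ell\le k\le n^{0.6}$ and $k_2\le2nL^2/k$. Given a good $M$, there are at most $d_k$ choices for $M\cap M'$. The matching $M\cup M'$ is reduced. If $k\le\ell_1$, then \eqref{eq:gap} with $\delta=8L^2/k$ and \eqref{eq:reduced} bound the expected number of pairs $(M,M\cup M')$ by $C\varkappa^2L^3/k$. If $k>\ell_1$, Lemma~\ref{lem:pairs}(a) bounds it by $Cn^2L^3/k$. Summing over $k$ gives
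\[
\E\Upsilon\le CL^4\ell^{-0.95}+CL^3\ell^2\ell_1^{-0.01}\le\ell^{-0.9}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
Write $\simeq$ and $\lesssim$ for equality and inequality up to a negligible additive term.

We first compare $V(g)$ with $V(f)$. For scores $0\le\varphi,\psi\le\ell^{0.4}$, separate the strictly comparable pairs from the others. By \eqref{eq:reduced} and Lemma~\ref{lem:good},
\begin{equation}\label{eq:upper}
\E[V(\varphi)V(\psi)]\lesssim\E[T(\varphi)T(\psi)].
\end{equation}
Since $T(1)=|I|$, it follows that $\E(V(1)-|I|)^2\simeq0$. Also $\E V(g)^2=O(L^2)$. By the Cauchy--Schwarz inequality and \eqref{eq:upper},
\[
\E[V(g)V(f)]=L^2\E[V(g)V(1)]-\E[V(g)V(L^2-f)]\gtrsim\E[T(g)T(f)].
\]
Together with \eqref{eq:upper} and Lemmas~\ref{lem:cov} and~\ref{lem:good}, this gives
\begin{equation}\label{eq:fg}
\Var(V(g)-V(f))\lesssim\Var(T(g)-T(f))=o(\sigma_n^2).
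\end{equation}

Next we transfer the moments of $T(f)$. There is an event $\mathcal A$, whose complement has negligible probability, on which $|V(1)-|I||$ and $\Upsilon$ are bounded by a negligible sequence. Fix $r$ and let $\varphi_h\in\{f,L^2-f\}$ for $h\le r$. In the expansion of $\prod_hV(\varphi_h)$, the tuples that cannot be ordered into a chain contribute a negligible amount on $\mathcal A$. Hence \eqref{eq:reduced} yields
\[
\E\Big[\one_{\mathcal A}\prod_hV(\varphi_h)\Big]\lesssim\E\prod_hT(\varphi_h).
\]
Summed over all $2^r$ choices, both sides are $\simeq(L^2|I|)^r$. So each of these inequalities holds with $\simeq$. In particular, $\E[\one_{\mathcal A}V(f)^r]\simeq\E T(f)^r$ for every $r$. By Lemma~\ref{lem:mom}, the method of moments and \eqref{eq:fg}, the variable $(V(g)-\E V(g))/\sigma_n$ converges in distribution to a standard Gaussian.

It remains to compare $V(g)$ with $S_n$. Adding any set of exposed rotations of length at most $\ell$ to a reduced $M$ gives a stable matching. From it we recover $M$ as the down-set generated by its rotations of length above $\ell$. Therefore
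\[
S_n\ge\sum_{M\text{ good}}2^{A_\ell^+(M)}\ge\frac neV(g).
\]
Theorem~\ref{thm:chain} for times in $I$, and \eqref{eq:crude} for the other times, give $\E S_n=nL/e+O(n\log L)$. Also $\E V(g)=L+O(\sqrt L)$. Thus the nonnegative variable $S_n-(n/e)V(g)$ has mean $O(n\sqrt L)=o(n\sigma_n)$. We conclude that $(S_n-nL/e)/(n\sigma_n/e)$ is asymptotically standard Gaussian, where $\sigma_n^2/e^2=e^{-3}L\log L/(8\log2-4)$.
\end{proof}

\section{Regions of short rotations and proof of Theorem~\ref{thm:chain}}\label{sec:proof}

We compute the factorial moments of $Z$ by inserting rotations into the chain as additional steps. First we need the value of $\Psi$ in Lemma~\ref{lem:formula}.

Consider step $h$ of a chain of bounded length under $\Q_\tau$. Let $m^\circ_{ij}$ indicate the edges formed before this step, and let $m'_{ij}$ indicate those formed in it. Put $p^\circ_{ij}:=\sum_{l<h}u_i^ly_j^l$ and $p'_{ij}:=u_i^hy_j^h$. Then
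\[
\Theta_h:=\sum_{i,j}\big(m'_{ij}p^\circ_{ij}+m^\circ_{ij}p'_{ij}+m'_{ij}p'_{ij}-p^\circ_{ij}p'_{ij}-\tfrac12(p'_{ij})^2\big)
\]
is the increment of $\sum_{\text{edges}}p_{ij}-\frac12\sum p_{ij}^2$, provided no couple is formed twice. Let $F_h$ be the number of earlier edges between $B_h$ and the husbands of $B_h$.

\begin{lemma}\label{lem:step}
Let $\alpha_h\ge n^{-0.02}$ and fix $C_0$. Outside an event of probability at most $e^{-cL^2}$, the following holds. If no couple is formed twice before step $h$, and $s_ly_j^l$ and $nu_i^l/s_l$ are at most $C_0L^2$ for all $i,j$ and $1\le l<h$, then
\[
\Theta_h=F_h/|B_h|-1+O(n^{-1/3}).
\]
\end{lemma}

The proof is in the Appendix. We also use a standard fact \cite[Chapter~4]{BHJ}. If $F$ positions of a $k\times k$ array are forbidden, with a bounded number in each row and column, then a uniform permutation avoids them with probability
\begin{equation}\label{eq:avoid}
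e^{-F/k}+O(1/k).
\end{equation}

A rotation has type \emph{at least} $(k,J,b)$ if its type is $(k,J',b)$ with $J'\supseteq J$. Call $\tau$ \emph{separated} if its entries lie in $[3\log L,L-3\log L]$ and consecutive entries differ by at least $n^{-0.01}$.

\begin{lemma}\label{lem:factorial}
Take any list of types $(k_\rho,J_\rho,b_\rho)$, $1\le\rho\le q$, with $0\le q\le L$. Count the chains together with $q$ distinct rotations of at least these types. At separated $\tau$, the expected count has density
\[
\Big(\frac ne\Big)^r\prod_\rho\frac1{k_\rho}\,\bigg[\prod_\rho e^{-2k_\rho(\tau_{\max J_\rho}-\tau_{\min J_\rho})}+O(n^{-1/10})\bigg],
\]
uniformly in the list and in $\tau$.
\end{lemma}

\begin{proof}
\emph{Step 1: the extended chain.} For a marked rotation, write $J=\{a,\dots,a'\}$. If $b\ge a$, it is minimal outside $M_b$, and we perform it immediately after $M_b$. If $b=a-1$, it is maximal in $M_a$, and we perform it immediately before $M_a$. Rotations assigned to the same position are disjoint and form one \emph{small} step, of size $K\le L\ell_1=n^{o(1)}$. By \eqref{eq:gap}, which also holds for the densities, we may discard the case where two consecutive $M_l$ differ only by small steps. We obtain a chain of length at most $3r$ with exactly $r$ other steps, called \emph{big}. The first step is big. From now on, $h$ indexes the extended chain.

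Conversely, let $\rho$ be a labelled cycle in a small step $h$. By the definition of an exposed rotation, $\rho$ has at least the prescribed type exactly when the following three conditions hold.
\begin{enumerate}
\item[(i)] Its women take part in no other step between $M_a$ and $M_{a'}$.
\item[(ii)] No man $i$ of $\rho$ has $X_{ij}<x_i^h$ and $Y_{ij}<y_j(M_a)$ for some $j$.
\item[(iii)] No woman $j$ of $\rho$ has $X_{ij}<x_i(M_{a'})$ and $Y_{ij}<y_j^{h-1}$ for some $i$.
\end{enumerate}

Apply Lemma~\ref{lem:formula} and integrate over the time gaps of the small steps. A $K$-element set has $K!/\prod k_\rho$ arrangements into labelled cycles of the prescribed lengths. By \eqref{eq:beta}, the required density is
\begin{equation}\label{eq:dens}
n^r\prod_\rho\frac1{k_\rho}\,\big(1+O(n^{-1/2})\big)\,\Q'[w'\Psi\Phi].
\end{equation}
Here $w'$ contains the factors of $w$ for the big steps, and $\Phi$ is the conditional probability of (i)--(iii) for all marked cycles. The probability law $\Q'$ differs from the reference law in the small steps. For each of them, $\alpha_h$ has the $\mathrm{Beta}(K,n-K)$ law and $B_h$ is a uniform $K$-element set, arranged uniformly into the labelled cycles. The integrand is zero if the resulting times are out of order.

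The variables \eqref{eq:dec} remain independent exponentials under $\Q'$, so $\Q'[(w'\Psi)^2]\le C$. By the Gamma representation of the Beta law, the increments in a small step can be written as $s_{h-1}\zeta_j^h/\Gamma_h$, $j\in B_h$. Here the $\zeta_j^h$ are independent standard exponentials, and $\Gamma_h$ is an independent $\mathrm{Gamma}(n-K)$ variable.

Events of probability $e^{-cL^2}$ under the reference law, uniformly in the times, keep such a bound under $\Q'$. Indeed, the label multiplicities and $\prod k_\rho$ are $e^{O(L^{3/2})}$. The factors $1/\alpha_h$ in \eqref{eq:beta} are absorbed by the Cauchy--Schwarz inequality, since $\Q_\tau(|B_h|\ge2)\le(n\alpha_h)^2$.

\emph{Step 2: the factor $\Psi$.} By standard tail bounds, outside an event of probability $e^{-cL^2}$ we have the following. All $\zeta_j^h$ and $s_hy_j^h$ are at most $L^2$. The small time gaps are at most $n^{-1+o(1)}$. With relative error $O(n^{-0.4})$, the weight $w'$ equals $1$, the sum $\sum_jy_j^h$ equals $n/s_h$, and the increment of the husband of $j\in B_h$ equals $s_h\zeta_j^h/n$. Consequently all $x_i^h,y_j^h$ are at most one, and $p_{ij}\le CL^4/n$.

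A small step changes only $n^{o(1)}$ rows of the arrays, so it has $|\Theta_h|\le n^{-1+o(1)}$. It repeats a couple with probability at most $n^{-1+o(1)}$. Expanding $\log(1-p_{ij})$ and using Lemma~\ref{lem:step}, we may replace $w'\Psi$ in \eqref{eq:dens} by
\begin{equation}\label{eq:mart}
e^{-r}\prod_{h\text{ big}}e^{F_h/|B_h|}\one\{\text{step }h\text{ repeats no couple}\},
\end{equation}
at a cost of $O(n^{-1/3})$. This expression is bounded. Condition on everything except the permutations in the big steps, with all variables labelled by women. Applying \eqref{eq:avoid} successively, from the last big step backwards, shows that the conditional mean of \eqref{eq:mart} is $e^{-r}+O(n^{-1/2})$.

\emph{Step 3: the factor $\Phi$.} A marked woman avoids the big steps between $M_a$ and $M_{a'}$ with probability $e^{-(\tau_{a'}-\tau_a)}(1+O(n^{-0.9}))$, independently of the others. Different small steps are disjoint with probability at least $1-n^{-1+o(1)}$. If $\tau_{a'}-\tau_a>L/10$ for some marked cycle, then (i) has probability $O(n^{-1/5})$, and the lemma follows by the Cauchy--Schwarz inequality. Assume the contrary.

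Given (i), edges cannot violate (ii) or (iii). For a non-edge, these conditions add to the staircase rectangles of areas
\[
u_i^h\big(y_j(M_a)-y_j^h\big)\quad\text{if }i\in\rho,
\qquad
(y_j^{h-1}-y_j^h)\big(x_i(M_{a'})-x_i^{h-1}\big)\quad\text{if }j\in\rho.
\]
Each area is at most $n^{-0.9+o(1)}$, and their sum is at most $n^{0.1+o(1)}$. Only $n^{o(1)}$ of the pairs concerned are edges or receive two rectangles. Put $\sigma:=\tau_{\max(a,b)}$ and $v_j:=s_{h-1}(y_j^{h-1}-y_j^h)$. Summing the areas with the estimates of Step~2, we find that, up to $O(n^{-1/4})$, the factor $\Phi$ equals
\[
\one\{\text{(i) holds}\}\prod_\rho\prod_{j\in\rho}
\exp\big(-\zeta_j^h(e^{\sigma-\tau_a}-1)-v_j(e^{\tau_{a'}-\sigma}-1)\big).
\]
This does not involve the permutations in the big steps. For each marked woman, the two exponential variables contribute $e^{\tau_a-\sigma}e^{\sigma-\tau_{a'}}=e^{-(\tau_{a'}-\tau_a)}$ to its mean. Condition (i) contributes the same factor again. Inserting this and Step~2 in \eqref{eq:dens} proves the lemma.
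\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
By \eqref{eq:crude}, times that are not separated contribute $O(n^{r-0.01}L^r)$ to either side. For separated $\tau$, let $\mu_\tau$ be the finite measure on values of $Z$ given by Lemma~\ref{lem:formula}, divided by $(n/e)^r$.

By inclusion--exclusion over the two ends of $J$, the indicator of an exact type is a signed sum of at most four indicators of ``at least'' types. The same signed sum turns \eqref{eq:overlap} into $\lambda_k(J)$. So, by Lemma~\ref{lem:factorial}, the joint factorial moments $m$ of $\mu_\tau$ and $m^*$ of $Z^*_\tau$ satisfy
\[
\sum_{\text{lists of }j\text{ types}}|m-m^*|\le Cn^{-1/10}(C\sqrt L)^j,\qquad 0\le j\le q:=\lfloor L\rfloor,
\]
where we used $H_{\ell_1}=O(\sqrt L)$.

Let $z$ be a count vector with $|z|<q$. In multi-index notation, Bonferroni's inequalities give
\[
\bigg|\mu_\tau(z)-\sum_{|z+z'|<q}\frac{(-1)^{|z'|}m_{z+z'}}{z!\,z'!}\bigg|\le\sum_{|z+z'|=q}\frac{m_{z+z'}}{z!\,z'!}.
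\]
The mass of $\{|z|\ge q\}$ is at most $\sum_{|z|=q}m_z/z!$. The same bounds hold for $Z^*_\tau$. Summing over $z$, the total variation norm of the difference of the two measures is at most
\[
Cn^{-1/10}e^{C\sqrt L}+(C\sqrt L)^q/q!=O(n^{-1/20}).
\]
Integration over $\tau$ completes the proof.
\end{proof}

\section*{Appendix: Proof of Lemma~\ref{lem:step}}

We use the bounded differences inequality \cite{McD}. Consider a function of $n$ independent variables, or of a uniform permutation of at most $n$ elements. If changing one variable, or applying one transposition, changes it by at most $\delta$, then it deviates from its mean by more than $t$ with probability at most $2\exp(-ct^2/(n\delta^2))$.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Drop the index $h$ from $\alpha,U,B,F,\xi,\zeta$, and label each man by his wife before the step. Write $\approx$ for equality up to $O(n^{-1/3})$ outside an event of probability at most $e^{-cL^2}$. Put $\beta_j:=\one\{j\in B\}$ and $z_j:=s_hy_j^h$. All these variables are independent, the $\beta_j$ being Bernoulli with mean $\alpha$ and the $z_j$ standard exponential.

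We may truncate $\xi_j$ and $\zeta_j$ at $L^2$. Under the hypothesis, this gives $z_j\le CL^2$. Both $|B|$ and $\sum\beta_j\zeta_j$ equal $n\alpha(1+O(n^{-0.4}))$ outside an event of the stated probability. All sums below are $O(L^8)$. So we may replace $p'_{ij}$ by $\beta_i\zeta_iz_j/n$ and $|B|$ by $n\alpha$. Concentration for sums of independent variables, applied in the first case given $B$ and the permutation, yields
\[
\sum_{i,j}m'_{ij}p'_{ij}\approx\alpha,\qquad \sum_ip'_{ii}\approx\alpha,\qquad \frac12\sum_{i,j}(p'_{ij})^2\approx2\alpha.
\]
This proves the lemma for $h=1$, where $\alpha=1$ and $m^\circ$, $p^\circ$ and $F$ vanish.

For $h\ge2$, condition on the earlier steps and put $b_j:=1-\exp(-Uy_j^{h-1})$. The conditional means of $\beta_j$ and $z_j$ are $b_j$ and $b_j/\alpha$. So, for $i\ne j$, the variables $p'_{ij}$ and $\beta_i\beta_j/(n\alpha)$ have the same conditional mean. Given also $B$, the mean of $m'_{ij}$ is $\beta_i\beta_j/|B|$. By hypothesis, $p^\circ_{ij}\le CL^4/n$, the rows and columns of $m^\circ$ have bounded sums, and $m^\circ_{ii}=1$. The bounded differences inequality, with $\delta=n^{-0.97}$, gives
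\begin{gather*}
\sum_{i,j}m'_{ij}p^\circ_{ij}\approx\frac1{n\alpha}\sum_{i\ne j}p^\circ_{ij}b_ib_j\approx\sum_{i,j}p^\circ_{ij}p'_{ij},\\
\sum_{i\ne j}m^\circ_{ij}p'_{ij}\approx\frac1{n\alpha}\sum_{i\ne j}m^\circ_{ij}b_ib_j\approx\frac1{|B|}\sum_{i\ne j}m^\circ_{ij}\beta_i\beta_j=\frac F{|B|}-1.
\end{gather*}
The two sums compared in the first line cancel in $\Theta_h$. The remaining terms give
\[
\Theta_h\approx\Big(\frac F{|B|}-1+\alpha\Big)+\alpha-2\alpha=\frac F{|B|}-1.\qedhere
\]
\end{proof}

\end{document}
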